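# A sharp infrared bound for isotropic nearest-neighbour models, with applications to height functions, colourings and the hard-core model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an isotropic nearest-neighbour spin system on $\mathbb Z^d$, $d\ge3$, has long-range order once the correlation across an edge exceeds the return probability of simple random walk. Hard constraints are allowed, and the interaction need not be positive definite. We deduce that:

- uniform homomorphisms $\mathbb Z^d\to\mathbb Z$ and uniform real Lipschitz functions are localized for every $d\ge3$;
- Kotecký's conjecture on the 3-state Potts antiferromagnet holds for every $d\ge3$;
- proper $q$-colourings are ordered for $q\le 2d-2$ when $d$ is large;
- the critical fugacity of the hard-core model is $e/(2d)+O(d^{-2})$.

## 1. Introduction

### 1.1 Previous results

**Height functions.** Kahn [Ka] proved that a uniform homomorphism from the Hamming cube to $\mathbb Z$ typically has bounded range. Galvin [Ga] showed that it typically takes at most five values, and raised the problem of treating other graphs. On $\mathbb Z^d$, Peled [Pe] proved bounded variance for *sufficiently large* $d$, and the variance is unbounded for $d=2$ [CPST]. Localization is expected for all $d\ge3$.

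For real-valued surfaces the question goes back to Brascamp, Lieb and Lebowitz [BLL]. The general results of [MP, Se] do not cover uniform Lipschitz functions (the hammock potential).

**Colourings.** Kotecký [Ko] conjectured in 1985 that the 3-state Potts antiferromagnet breaks the sublattice symmetry at low temperature for all $d\ge3$. This is known for sufficiently large $d$, by [Pe, GKRS] at zero temperature and [FS] at positive temperature. For proper $q$-colourings, Peled and Spinka [PS] proved long-range order when $d\ge Cq^{10}\log^2q$. The Gibbs measure is unique for $q>3.53d$ [GMP], and a threshold $q\approx2d$ was suggested in [KSS].

**Hard-core model.** The Gibbs measure is unique at fugacities $z\le e/(2d)$ [We]. Galvin and Kahn [GK] proved non-uniqueness for $z\ge d^{-1/4+o(1)}$. The best result is that of Hadas and Peled [HP], who proved it for $z>C(\log d)/d$ and conjectured that the threshold is asymptotic to $e/(2d)$.

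**Infrared bounds.** The method of Fröhlich, Simon and Spencer [FSS, FILS] works for all $d\ge3$. It needs an interaction of a special positive type, which none of the models above has.

### 1.2 New results

Let $dk$ be normalized Lebesgue measure on $[-\pi,\pi]^d$. For $d\ge 3$ put
$$\hat D(k)=\frac1d\sum_i\cos k_i,\qquad W_d=\int\frac{dk}{1-\hat D(k)},\qquad p_d=1-\frac1{W_d}.$$
Thus $p_d$ is the return probability of simple random walk. Classically (see [Mo]),
$$p_3\approx0.3405,\quad p_4\approx0.1932,\quad p_5\approx0.1352,\quad p_6\approx0.1047,\qquad 1/p_d=2d-2+O(1/d).$$
By Jensen's inequality, $W_d\le W_3<1.52$.

A *spin system* consists of a standard Borel probability space $(\Sigma,\lambda)$ and a symmetric measurable weight $w:\Sigma^2\to[0,1]$. We assume that $w$ is bounded away from zero on some product of two sets of positive measure. A *Gibbs measure* is a law on $\Sigma^{\mathbb Z^d}$ under which, for each finite $\Lambda$, the conditional law of $\sigma_\Lambda$ given the other spins is proportional to $\prod w(\sigma_x,\sigma_y)\,d\lambda^\Lambda$. The product is over the edges meeting $\Lambda$.

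**Theorem 1.** *Let $d\ge3$. For every spin system and every bounded measurable $\varphi:\Sigma\to\mathbb R^n$ there is a Gibbs measure $\mu$, invariant under all automorphisms of $\mathbb Z^d$, such that*
$$G(x):=\mu\big(\varphi(\sigma_0)\cdot\varphi(\sigma_x)\big)=a+b\,(-1)^{x_1+\dots+x_d}+\int e^{ik\cdot x}S(k)\,dk .$$
*Here $a,b,S\ge0$, the function $(1-\hat D)S$ is nondecreasing in each $|k_i|$, and*
$$\Big|\int\hat D\,S\,dk\Big|\le p_d\int S\,dk.\tag{1}$$

Since $G(0)=a+b+\int S$ and $G(e_1)=a-b+\int\hat DS$, inequality (1) says that
$$(1-p_d)\,a\ \ge\ (1+p_d)\,b+G(e_1)-p_dG(0),\tag{2}$$
$$(1-p_d)\,b\ \ge\ (1+p_d)\,a-G(e_1)-p_dG(0).\tag{3}$$
So $|G(e_1)|>p_dG(0)$ forces $a>0$ or $b>0$. The constant $p_d$ is optimal: the massive Gaussian free field has $a=b=0$, and $G(e_1)/G(0)\to p_d$ as the mass tends to zero.

**Theorem 2 (height functions).** *Let $d\ge3$.*

*(a) Let $\Lambda\subset\mathbb Z^d$ be finite, with outer vertex boundary $\partial\Lambda$ in the even sublattice. Let $f$ be uniform among the homomorphisms $\Lambda\cup\partial\Lambda\to\mathbb Z$ that vanish on $\partial\Lambda$. Then*
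$$\mathbf E f_x^2\le W_d+\tfrac12<2.02\qquad\text{for all }x\in\Lambda.$$

*(b) Let $\mathbb K$ be $\mathbb Z$ or $\mathbb R$. Let $w_0:\mathbb K\to[0,1]$ be even, measurable, supported in $[-R,R]$, and bounded away from zero on some nonempty open subset of $\mathbb K$. Then the $\mathbb K$-valued surface with edge weights $w_0(f_x-f_y)$ has a translation-invariant Gibbs measure with $\mathbf Ef_0^2\le W_dR^2/2+1/4$.*

Part (b) includes the hammock potential and integer $R$-Lipschitz functions for every $R$.

The $q$-state Potts antiferromagnet has $w(i,i)=e^{-\beta}$ and $w(i,j)=1$ for $i\ne j$. The case $\beta=\infty$ gives proper colourings.

**Theorem 3 (colourings).** *Let $d\ge3$, $q\ge2$ and $0<\beta\le\infty$ satisfy*
$$\frac{1-e^{-\beta}}{q-1+e^{-\beta}}>p_d.$$
*Then there is a Gibbs measure, invariant under even translations, in which the colours of even and odd sites have different laws. For $\beta=\infty$ it has maximal entropy.*

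For $q=3$ this covers all $d\ge3$ and $\beta\ge3/2$, which proves Kotecký's conjecture. For proper colourings it covers all $q<1+1/p_d$. In particular it covers $q\le2d-2$ for $d=4,5,6$ and for all large $d$.

**Theorem 4 (hard-core model).** *There is a constant $C$ such that, for all large $d$, the hard-core model on $\mathbb Z^d$ has several Gibbs measures at every fugacity $z\ge e/(2d)+C/d^2$.*

With Weitz's bound, this proves the conjecture of Hadas and Peled.

Unlike [PS], we do not classify the ordered states. The case of four colours on $\mathbb Z^3$ is narrowly missed, since $1/3<p_3$.

### 1.3 Plan of the proof

We use two mirrors through lattice sites, with normals $\alpha=e_1$ and $\alpha=e_1-e_2$. For either one, let $\theta$ be the reflection in $\alpha^\perp$, let $t(x)=\alpha\cdot x$, and let $H=\{x\in\mathbb Z^d:t(x)\ge0\}$.

Call $G:\mathbb Z^d\to\mathbb R$ *admissible* if it is positive definite, invariant under signed permutations of the coordinates, and satisfies, for both mirrors,
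$$\sum_{x,y\in H}u(x)u(y)\,G(x-\theta y)\ge0\quad\text{for all finitely supported real }u.\tag{RP}$$

Write $B_L=[-L,L]^d\cap\mathbb Z^d$, and let
$$\mathsf P=\lim_{L\to\infty}|B_L|^{-1}\log\int\prod_{xy\subset B_L}w(\sigma_x,\sigma_y)\,d\lambda^{B_L}$$
be the pressure. Theorem 1 follows from two propositions.

**Proposition A.** *For $d\ge3$, every admissible $G$ has a decomposition with the properties listed in Theorem 1.*

**Proposition B.** *For every spin system and bounded measurable $\varphi$ there is an automorphism-invariant Gibbs measure $\mu$ whose two-point function $G$ is admissible. Moreover, its marginal on any cube $B$ satisfies the relative entropy bound*
$$\operatorname{Ent}(\mu_B\,|\,\lambda^B)\le-\mathsf P\,|B|.\tag{4}$$

Proposition A is proved by analytic continuation in two momenta at once. Proposition B is not automatic, because a diagonal mirror does not disconnect a torus and free boundary conditions are not translation invariant. We select a suitable state by a vanishing perturbation.

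The one-variable spectral representation in Lemma 2 is classical; see [AD] for both mirrors in the Ising model. Qiu [Qi] has recently used the two kinds of mirror to study rotational invariance of two-point functions. Lemma 3 is a version of the Bernstein and Malgrange–Zerner theorems on separately analytic functions.

## 2. Proof of Proposition A

### 2.1 Restrictions to lines

Let $I=(-1,1)$. Let $\mathcal C$ be the class of functions
$$s(c)=\int_{[-1,1]}\frac{\tau(du)}{1-uc},\qquad c\in I,$$
where $\tau$ is a finite positive measure. These functions are convex, and $\mathcal C$ is invariant under $c\mapsto-c$.

The map $\tanh$ sends the strip $\Xi=\{|\operatorname{Im}\xi|<\pi/2\}$ conformally onto $\Omega=(\mathbb C\setminus\mathbb R)\cup I$. It preserves the sign of the imaginary part, and it sends $\{|\operatorname{Im}\xi|<\pi/4\}$ onto the unit disc.

**Lemma 1.** *A function $s:I\to\mathbb R$ lies in $\mathcal C$ if and only if $\Phi(\xi)=s(\tanh\xi)/\cosh\xi$ extends holomorphically to $\Xi$ with $\operatorname{Re}\Phi\ge0$. If $s\in\mathcal C$ and $M>0$, then $s/(1+Ms)\in\mathcal C$.*

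*Proof.* The variable $\rho=\tanh(\xi/2)$ ranges over the unit disc. By Herglotz's theorem, the holomorphic functions with nonnegative real part that are real on the real axis are exactly
$$\int_{[-1,1]}\frac{1-\rho^2}{1-2u\rho+\rho^2}\,\tau(du)=\int_{[-1,1]}\frac{\tau(du)}{\cosh\xi-u\sinh\xi}.$$
This proves the first claim. If $s\not\equiv0$, then $s/(1+Ms)$ corresponds to $(1/\Phi+M\cosh\xi)^{-1}$. The second claim follows because $\operatorname{Re}\cosh\xi>0$ on $\Xi$. ∎

A measurable function on $I^n$ is *separately in $\mathcal C$* if, on almost every coordinate line, it agrees almost everywhere with a member of $\mathcal C$. For a symmetric function $s$ on $I^2$, define a symmetric function $\tilde s$ almost everywhere on $I^2$ by
$$\tilde s(\cos r_1,\cos r_2)=s\big(\cos(r_1+r_2),\cos(r_1-r_2)\big).$$
The arguments $(P,Q)$ of $\tilde s$ and $(c_1,c_2)$ of $s$ are related by
$$c_1+c_2=2PQ,\qquad c_1c_2=P^2+Q^2-1.\tag{5}$$

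**Lemma 2.** *Let $G(x)=\int e^{ik\cdot x}\nu(dk)$ be admissible. Then $\nu=a\delta_0+b\delta_{(\pi,\dots,\pi)}+S\,dk$. As a function of the variables $c_i=\cos k_i$, the density $S$ is symmetric and separately in $\mathcal C$. For almost every $(c_3,\dots,c_d)$, the section $s=S(\cdot,\cdot,c_3,\dots,c_d)$ has $\tilde s$ separately in $\mathcal C$.*

*Proof.* Disintegrate $\nu$ over $k'=(k_2,\dots,k_d)$, and let $m_n(k')$ be the Fourier coefficients of the conditional law of $k_1$. They are real by symmetry.

The kernel in (RP) is real and symmetric, so (RP) also holds as a Hermitian form. Apply it with $\alpha=e_1$ to $u_1(x_1)u_2(x_2,\dots,x_d)$, where $u_1$ is real. This gives
$$\int|\hat u_2(k')|^2\sum_{n,n'\ge0}u_1(n)u_1(n')\,m_{n+n'}(k')\,d\nu\ge0 .$$
Let $u_2$ be arbitrary and $u_1$ rational. We find that the Hankel matrix $(m_{n+n'}(k'))$ is positive semidefinite for $\nu$-almost every $k'$. Its entries are bounded, so by Hamburger's theorem $(m_n)_{n\ge0}$ is the moment sequence of a measure on $[-1,1]$.

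The conditional law of $k_1$ is therefore a mixture of atoms at $0,\pi$ and Poisson kernels $(1-\rho^2)/(1-2\rho\cos k_1+\rho^2)$. In other words:

(∗) *Apart from atoms at $0$ and $\pi$, the conditional law has a density which, as a function of the cosine, lies in $\mathcal C$.*

For the diagonal mirror, put $\tilde G(x_1+x_2,x_1-x_2,x_3,\dots)=G(x)$, and put $\tilde G=0$ at the remaining points of $\mathbb Z^d$. The spectral measure of $\tilde G$ is the lift of $\nu$ under the double cover $(k_1,k_2)=(r_1+r_2,r_1-r_2)$. The function $\tilde G$ satisfies (RP) for the sign change of its second coordinate, because that form splits into two copies of the diagonal form for $G$. Hence (∗) also holds for $r_2$ given $(r_1,k_3,\dots,k_d)$. The atoms now lie on $\{k_1=k_2\}$.

The set $\{k_1\in\{0,\pi\},\ k_2\ne k_1\}$ meets each of these diagonal lines in finitely many points and avoids the atoms. So it is $\nu$-null. Let $\nu'$ be $\nu$ with its atoms at $0$ and $(\pi,\dots,\pi)$ removed. By symmetry, $\nu'$ gives no mass to any set $\{k_i\in\{0,\pi\}\}$.

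Let $\mathcal A_i$ denote averaging over translations of $k_i$. By (∗), $\nu'\ll\mathcal A_i\nu'$ for each $i$. Averaging preserves $\ll$, so
$$\nu'\ll\mathcal A_1\nu'\ll\mathcal A_1\mathcal A_2\nu'\ll\dots\ll\mathcal A_1\cdots\mathcal A_d\nu'.$$
The last measure is a multiple of $dk$. Thus $\nu'=S\,dk$, and the remaining claims are the two versions of (∗). ∎

### 2.2 Two variables at once

**Lemma 3.** *Let $s$ be bounded on $I^n$ and separately in $\mathcal C$. Then*
$$\Phi(\xi)=s(\tanh\xi_1,\dots,\tanh\xi_n)\Big/\prod_i\cosh\xi_i$$
*agrees almost everywhere with a function holomorphic in the tube $\sum_i|\operatorname{Im}\xi_i|<\pi/2$. If $n=2$, then $\operatorname{Re}\Phi\ge0$ in the tube.*

*Proof.* A bounded member of $\mathcal C$ has $\tau(\{\pm1\})=0$. For $|u|<1$, the function $1/(\cosh\xi-u\sinh\xi)$ is a positive multiple of a translate of $\operatorname{sech}$. So on almost every coordinate line, $\Phi$ is the convolution of $\operatorname{sech}$ with a positive measure. The Fourier transform of $\operatorname{sech}$ is $\pi\operatorname{sech}(\pi\omega/2)$. Hence
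$$|\hat\Phi(\omega)|\le2\|\Phi\|_1\exp\big(-\tfrac\pi2\max_i|\omega_i|\big).$$
Fourier inversion gives the extension, which is bounded on each smaller closed tube.

Let $n=2$. By Lemma 1 and continuity, $\operatorname{Re}\Phi\ge0$ whenever one variable is real. For real $\xi,\eta$ and $0<\kappa<\pi/2$, and for any choice of signs, consider
$$z\mapsto\Phi\big(\xi\pm\kappa z,\ \eta\pm\kappa(i-z)\big),\qquad0\le\operatorname{Im}z\le1.$$
This function is bounded and holomorphic, and its real part is nonnegative on the boundary. By Phragmén–Lindelöf the same holds inside. These strips cover the tube. ∎

From now on we use the analytic versions of such functions.

**Lemma 4.** *Let $s$ be bounded, symmetric and separately in $\mathcal C$ on $I^2$.*

*(i) There is a real-analytic function $g$ on the triangle $\Delta=\{(x,y):|x|<1+y<2\}$ with $s(X,Y)=g(X+Y,XY)$.*

*(ii) Let $m\in\mathbb R$ and $\kappa>0$ satisfy $m^2+\kappa<1$. On the part of the line $y=mx-m^2-\kappa$ where $|x|<1+y$, we have*
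$$g(x,y)=\int_{[-1,1]}\frac{\tau(du)}{1+y-ux}$$
*for some finite positive measure $\tau$. In particular, $g$ is convex on this segment.*

*Proof.* (i) By Lemma 3, $s$ extends to a symmetric holomorphic function on the image $U$ of the tube under $\tanh\times\tanh$. It is therefore a holomorphic function $g$ of $(X+Y,XY)$.

If $(x,y)\in\Delta$, then both roots $X,Y$ of $T^2-xT+y$ lie in the unit disc. So $(X,Y)\in U$, and $g$ is analytic at $(x,y)$.

(ii) Put $A=1-m^2-\kappa>0$, and parametrize the complexified line by
$$x=\frac{AZ}{1-mZ},\qquad1+y=\frac A{1-mZ},\qquad Z=\frac x{1+y}\in\Omega.$$
The roots satisfy $(X-m)(Y-m)=-\kappa$. We claim that $X=\tanh\xi$ and $Y=\tanh\eta$ with $(\xi,\eta)$ in the tube.

If $Z\in I$, the quadratic is negative at $m$ and positive at $\pm1$, so $X,Y\in I$.

If $\operatorname{Im}Z>0$, then $\operatorname{Im}x>0$. The identity $(X-m)-\kappa/(X-m)=x-2m$ shows that $\operatorname{Im}X>0$, and likewise $\operatorname{Im}Y>0$. Thus $\operatorname{Im}\xi,\operatorname{Im}\eta\in(0,\pi/2)$. Since $\tanh(\xi+\eta)=Z$ has positive imaginary part, $\operatorname{Im}(\xi+\eta)<\pi/2$. The case $\operatorname{Im}Z<0$ is conjugate to this one, and the claim follows.

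Now $\zeta=\xi+\eta$ is the point of $\Xi$ with $\tanh\zeta=Z$, and $\cosh\zeta=(1+y)\cosh\xi\cosh\eta$. Therefore
$$(1+y)\,g(x,y)/\cosh\zeta=\Phi(\xi,\eta).$$
The left side is holomorphic in $\zeta\in\Xi$, and the right side has nonnegative real part. By Lemma 1, the function $Z\mapsto(1+y)g(x,y)$ lies in $\mathcal C$. This is the stated formula. ∎

**Lemma 5.** *Let $s$ be bounded and symmetric on $I^2$, with both $s$ and $\tilde s$ separately in $\mathcal C$. Then*
$$(c_1-c_2)(\partial_1s-\partial_2s)\le0,\qquad\partial_1\partial_2s\ge0 .$$

*Proof.* Take $g$ from Lemma 4(i). We first show that
$$g_y\ge0,\qquad g_{yy}\le\frac{2g_y}{1-y}\qquad\text{on }\Delta.\tag{6}$$
The hypotheses are preserved by $c\mapsto-c$. By this symmetry and continuity, it suffices to treat a fixed $x\in(0,2)$.

Put $\kappa=x/2$, and apply Lemma 4(ii) with $m=0$ to $(X,Y)\mapsto\tilde s(X,-Y)$, which is symmetric by (5). We find that on the curve
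$$PQ=\kappa,\qquad P-Q=(1-\kappa)Z,\qquad Z\in I,$$
the function $\tilde s(P,Q)$ lies in $\mathcal C$ as a function of $Z$. By (5), for $Z\neq0$ it equals $g(x,x-1+z)$, where $z=(1-\kappa)^2Z^2$. So it is even in $Z$. Averaging over $\pm Z$ gives
$$g(x,x-1+z)=\int\frac{\tau'(dv)}{1-vz},\qquad0<z<(1-\kappa)^2,$$
with $\tau'$ a positive measure of compact support in $[0,\infty)$.

The right side is a power series in $z$ with nonnegative coefficients. The left side is analytic on the longer interval $0<z<2-x$. By Pringsheim's theorem, the radius of convergence is at least $2-x$. So $\tau'$ is supported on $[0,1/(2-x)]$, and the formula holds for $0<z<2-x$. With $y=x-1+z$, on the support of $\tau'$ we have
$$0\le\frac v{1-vz}\le\frac1{2-x-z}=\frac1{1-y}.$$
Differentiating under the integral now gives (6).

The first assertion of the lemma follows from $\partial_1s-\partial_2s=(c_2-c_1)g_y$.

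For the second, put $m=(c_1+c_2)/2$ and $h=(c_1-c_2)/2$. By continuity we may assume $h\ne0$. We have $m^2+h^2<1$, and the line of Lemma 4(ii) with $\kappa=h^2$ passes through
$$(x,y)=(c_1+c_2,\,c_1c_2)=(2m,\,m^2-h^2).$$
Convexity on that line and (6) give
$$\partial_1\partial_2s=g_y+\big(g_{xx}+2mg_{xy}+m^2g_{yy}\big)-h^2g_{yy}\ \ge\ g_y\,\frac{1-y-2h^2}{1-y}.$$
This is nonnegative, because $1-y-2h^2=1-m^2-h^2>0$. ∎

### 2.3 Monotonicity

Take $S$ from Lemma 2 and fix $M>0$. By Lemmas 1–3, the bounded function $S_M=S/(1+MS)$ has a real-analytic version on $I^d$. It is convex in each variable, and Lemma 5 applies on almost every coordinate 2-plane. By continuity,
$$F:=1-MS_M=\frac1{1+MS}$$
satisfies, everywhere on $I^d$ and for all $i,j$,
$$F\ge0,\qquad\partial_i\partial_jF\le0,\qquad\partial_jF\le\partial_iF\ \text{ if }c_j\le c_i.$$

Fix $c\in I^d$ and $\gamma\in(\max_ic_i,1)$. Move from $c$ to $(\gamma,\dots,\gamma)$ by raising $c_1$ to $\gamma$, then $c_2$, and so on. Along this path $\partial_1F$ is nonincreasing. While the $j$th coordinate is being raised, $\partial_jF\le\partial_1F$. Hence
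$$0\le F(\gamma,\dots,\gamma)\le F(c)+\partial_1F(c)\sum_i(\gamma-c_i).$$
Let $\gamma\uparrow1$, and put $\varepsilon=\sum_i(1-c_i)=d(1-\hat D)$. We obtain $F+\varepsilon\,\partial_1F\ge0$, that is, $\partial_1(F/\varepsilon)\ge0$. The same holds in every coordinate.

It follows that $\varepsilon S=\lim_{M\to\infty}\varepsilon/(MF)$ has a version that is nonincreasing in every $c_i$. This is the required monotonicity.

Under $dk$ the variables $c_i$ are independent, and $1/(1-\hat D)$ is increasing in each of them. Harris's inequality gives
$$\int S=\int(1-\hat D)S\cdot\frac1{1-\hat D}\le W_d\int(1-\hat D)S,$$
which says that $\int\hat DS\le p_d\int S$. The function $S(-c)$ also has the properties in Lemma 2, and this gives the other half of (1). ∎

## 3. Proof of Proposition B

Write $\varphi_x=\varphi(\sigma_x)$. In a finite volume we set $\varphi_x=0$ outside the volume. Scalar kernels act on $\mathbb R^n$-valued functions componentwise.

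### Step 1. A strictly reflection-positive kernel

Let $D_1$ be the transition operator of simple random walk. Let $D_2$ be that of the walk with uniform steps $\pm e_i\pm e_j$, $i\ne j$. For $r=1,2$ and integers $l\ge2$, put
$$J_{r,l}=(1-D_r/l)^{-1},\qquad J=\delta\sum_{r,l}2^{-l}J_{r,l},$$
where $\delta>0$ is fixed until Step 4. The kernel $J$ is automorphism invariant and decays exponentially.

Fix one of the two mirrors. Let $A_{r,l}$ and $A$ be the bounded symmetric operators on $\ell^2(H)$ with kernels $J_{r,l}(x,\theta y)$ and $J(x,\theta y)$. Let $\mathcal V$ be the linear span of the functions $A_{r,l}\mathbf 1_{\{x\}}$, $x\in H$. For $v\in\mathcal V$, define
$$K=\sum_{z:\,t(z)=0}v(\cdot-z)\otimes v(\cdot-z).$$

**Lemma 6.** *(i) Each $A_{r,l}$ is positive semidefinite. (ii) $\mathcal V$ is dense in $\ell^1(H)$. (iii) For each $v\in\mathcal V$ there is $\eta>0$ with $0\le\eta K\le A$.*

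*Proof.* (i) Write $J'=J_{r,l}$. For $u$ supported in $H$, put $u_\pm=u\pm u\circ\theta$. Then
$$4\langle u,A_{r,l}u\rangle=\langle u_+,J'u_+\rangle-\langle u_-,J'u_-\rangle,$$
$$\langle u_\pm,J'u_\pm\rangle=\max_g\big(2\langle u_\pm,g\rangle-\|g\|^2+\langle g,D_rg\rangle/l\big).$$
The maximizer $g$ for $u_-$ is odd under $\theta$. Let $g'$ be the even function that equals $g$ on $H$. Then $\langle u_+,g'\rangle=\langle u_-,g\rangle$ and $\|g'\|=\|g\|$. Any step of either walk that jumps over the mirror joins a point to its mirror image. Hence $\langle g',D_rg'\rangle\ge\langle g,D_rg\rangle$, which proves (i).

(ii) Suppose that $g\in\ell^\infty(H)$ annihilates $\mathcal V$, and extend $g$ by zero. Let $t(x)\le0$. The power series $\sum_j s^j(D_r^jg)(x)$ vanishes at every $s=1/l$, so $(D_r^jg)(x)=0$ for all $j\ge0$.

If $g\ne0$, choose $y$ with $g(y)\ne0$ and $j=t(y)$ minimal, and put $x=y-j\alpha$. Take $r=1$ for the coordinate mirror and $r=2$ for the diagonal one. Then $t(x)\le0$, and the only $j$-step path from $x$ to $\{t\ge j\}$ is the straight path to $y$. So $(D_r^jg)(x)\ne0$, a contradiction. The Hahn–Banach theorem gives (ii).

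(iii) The operators $A_{r,l}$ commute with translations along the mirror. Summing over the finitely many pairs $(r,l)$ that occur in $v$, we get
$$\langle g,Kg\rangle\le C\sum\|A_{r,l}g\|^2\le C'\sum\langle g,A_{r,l}g\rangle\le C''\langle g,Ag\rangle.\qquad∎$$

### Step 2. Perturbed pressures

Let $E(\varphi)=\sum_{x,y}Q(x,y)\,\varphi_x\cdot\varphi_y$, where $Q$ decays exponentially and is invariant under a finite-index sublattice. Put
$$Z_\Lambda(E)=\int e^{E(\varphi)}\prod_{xy\subset\Lambda}w(\sigma_x,\sigma_y)\,d\lambda^\Lambda .$$
Our assumption on $w$ gives $|\log Z_\Lambda|\le C|\Lambda|$. Since $w\le1$, for disjoint sets $\Lambda_i\subset\Lambda$ we have
$$\log Z_\Lambda\le\sum_i\big(\log Z_{\Lambda_i}+C|\partial\Lambda_i|\big)+C\Big|\Lambda\setminus\bigcup_i\Lambda_i\Big|.$$
Periodic translates of any large box nearly fill any much larger box. Hence $|\Lambda|^{-1}\log Z_\Lambda(E)$ has a single limit $\mathsf P(E)$ along rectangular boxes, of any orientation, whose sides tend to infinity.

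Fix $v\in\mathcal V$ and $\eta$ as in Lemma 6(iii). Let $\bar v$ be $v$ with its values on the mirror halved. For $z\in\mathbb Z^d$ and even $N$, define
$$V_z=\Big(\sum_{x\in H}\bar v(x)\varphi_{z+x}\Big)\cdot\Big(\sum_{y\in H}\bar v(y)\varphi_{z+\theta y}\Big),$$
$$E_*=\tfrac12\langle\varphi,J\varphi\rangle,\qquad E_N=E_*-\eta\sum_{z:\,t(z)\in N\mathbb Z}V_z .$$

### Step 3. The terms $-\eta V_z$ do not raise the pressure

**Lemma 7.** *We have $\mathsf P(E_N)\le\mathsf P(E_*)+Ce^{-cN}$, with $C,c>0$ independent of $N$.*

*Proof.* Let $\Lambda$ be the set of lattice points with $0\le t\le MN$ whose orthogonal projection onto $\alpha^\perp$ lies in a fixed cube of side $R$. Cut $\Lambda$ into the closed slabs
$$\Lambda_j=\Lambda\cap\{jN\le t\le(j+1)N\},\qquad0\le j<M.$$
An edge changes $t$ by at most one, so every edge of $\Lambda$ lies in a slab.

Since $N$ is even, translations parallel to $\alpha$ identify all slabs with $\Lambda_0$, and all their faces with the face $t=0$. Let $\psi_j$ be the restriction of $\varphi$ to $\Lambda_j$, halved on both faces and viewed as a function on $\Lambda_0$. Let $\psi_j'$ be its reflection in the mid-plane $t=N/2$. Then
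$$E_N=\frac12\sum_{j=0}^{M-1}\langle\psi_j,J\psi_j\rangle+\sum_{j=1}^{M-1}\langle\psi'_{j-1},(A-\eta K)\psi_j\rangle+O\big(e^{-cN}|\Lambda|\big)+O_N(|\partial\Lambda|).\tag{7}$$
Indeed, apart from boundary terms, we have only dropped interactions between points at distance at least a constant times $N$. The same formula with $\eta=0$ holds for $E_*$.

From now on $A$ and $K$ denote their compressions to $\Lambda_0$. They still satisfy $0\le A-\eta K\le A$. For a positive semidefinite matrix $B$, let $Y_M(B)$ be the partition function on $\Lambda$ whose exponent is the two sums in (7), with $B$ in place of $A-\eta K$.

We express $Y_M(B)$ by a transfer operator. Let $\mathfrak F$ be the symmetric Fock space over $(\mathbb R^n)^{\Lambda_0}$. Its exponential vectors $\mathfrak e(\psi)=\bigoplus_{j\ge0}\psi^{\otimes j}/\sqrt{j!}$ satisfy $\langle\mathfrak e(\psi),\mathfrak e(\chi)\rangle=e^{\langle\psi,\chi\rangle}$.

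Give the spin configurations on a face the measure $\prod w\,d\lambda$, the product being over the edges inside the face. This measure has mass at most one. Let $\mathcal H$ be the corresponding $L^2$ space of $\mathfrak F$-valued functions. Define $T_B$ on $\mathcal H$ by the kernel
$$T_B(\omega,\omega')=\int e^{\langle\psi_0,J\psi_0\rangle/2}\ \big|\mathfrak e(B^{1/2}\psi_0)\big\rangle\big\langle\mathfrak e(B^{1/2}\psi_0')\big|\ \prod w\,d\lambda .$$
Here $\omega,\omega'$ are the spins on the two faces of $\Lambda_0$. The integral is over the remaining spins of $\Lambda_0$, and the product is over its remaining edges.

The kernel is bounded in Hilbert–Schmidt norm, so $T_B$ is Hilbert–Schmidt. Reflection in the mid-plane shows that $T_B$ is self-adjoint. If $\mathbf 1\in\mathcal H$ is the constant function $\mathfrak e(0)$, then $\|\mathbf 1\|\le1$ and
$$Y_M(B)=\langle\mathbf 1,T_B^M\mathbf 1\rangle.$$

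Since $0\le A-\eta K\le A$, there is a contraction $U$ with $(A-\eta K)^{1/2}=UA^{1/2}$. The contraction $\Gamma=\bigoplus_jU^{\otimes j}$ sends $\mathfrak e(\psi)$ to $\mathfrak e(U\psi)$. Hence $T_{A-\eta K}=\Gamma T_A\Gamma^*$. For even $M$ we obtain
$$Y_M(A-\eta K)\le\|T_A\|^M\le\operatorname{Tr}T_A^M\le C_{R,N}\,Y_{M-1}(A).$$
For the last inequality, note that the trace is the partition function of a ring of $M$ slabs, with nonnegative integrand. We bound by a constant the factors belonging to one slab, including its couplings to its two neighbours.

Take logarithms, divide by $|\Lambda|$, and let $M\to\infty$ and then $R\to\infty$. By (7) and Step 2, the lemma follows. ∎

### Step 4. The limiting state

Let $\mu_L^\delta$ be the probability measure on $\Sigma^{B_L}$ with partition function $Z_{B_L}(E_*)$. Put
$$G_L^\delta(x)=|B_L|^{-1}\sum_z\mu_L^\delta(\varphi_z\cdot\varphi_{z+x}).$$
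Extend $\mu_L^\delta$ by independent $\lambda$-spins, and let $\bar\mu_L^\delta$ be its average over translations by $B_L$. These objects depend neither on $v$ nor on the mirror.

The density of $\mu_L^\delta$ is at most $\exp\big((-\mathsf P+C\delta+o(1))|B_L|\big)$. Relative entropy with respect to a product measure is convex, and it is superadditive over disjoint sets. Split the translates of a cube $B$ into $|B|$ tilings of $\mathbb Z^d$. This gives
$$\operatorname{Ent}\big((\bar\mu_L^\delta)_B\,|\,\lambda^B\big)\le(-\mathsf P+C\delta+o(1))\,|B|.\tag{8}$$
The local densities are therefore uniformly integrable. Along a subsequence, $\bar\mu_L^\delta$ converges to a measure $\mu^\delta$ on all bounded measurable local functions. The limit is automorphism invariant, and it satisfies (8) by lower semicontinuity. Its two-point function is $G^\delta=\lim G_L^\delta$.

Let $E_{N,j}$ be defined like $E_N$, with $N\mathbb Z+j$ in place of $N\mathbb Z$. It is a translate of $E_N$, so it has the same pressure. By Jensen's inequality,
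$$\sum_{j=0}^{N-1}\log\frac{Z_{B_L}(E_{N,j})}{Z_{B_L}(E_*)}\ge-\eta\sum_{z\in\mathbb Z^d}\mu_L^\delta(V_z)=-\eta|B_L|\sum_{x,y\in H}\bar v(x)\bar v(y)G_L^\delta(x-\theta y).$$
Divide by $|B_L|$, let $L\to\infty$, and apply Lemma 7. We get
$$\eta\sum_{x,y\in H}\bar v(x)\bar v(y)G^\delta(x-\theta y)\ge-CNe^{-cN}.$$
Now let $N\to\infty$. The functions $\bar v$ are dense in $\ell^1(H)$ and $G^\delta$ is bounded, so $G^\delta$ satisfies (RP). This holds for both mirrors.

Finally, by (8), $\mu^\delta$ converges locally along some sequence $\delta\downarrow0$. The limit $\mu$ satisfies (4) and has an admissible two-point function.

Under $\mu_L^\delta$, consider the conditional law of the spins in a set $\Lambda$ in the interior of $B_L$. Its density with respect to the unperturbed Gibbs kernel lies between $e^{-C\delta|\Lambda|}$ and $e^{C\delta|\Lambda|}$. That kernel maps bounded local functions to bounded local functions. So the Gibbs equations hold for $\mu$. This proves Proposition B, and with it Theorem 1. ∎

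## 4. Colourings and the hard-core model

We use two standard facts (see [Ge, Chapters 14–16]).

- Almost every ergodic component of a periodic Gibbs measure is a Gibbs measure, and the entropy is the average of the entropies of the components.
- Translation-invariant Gibbs measures are tangent to the pressure whenever the pressure does not depend on the boundary condition. This applies to the Potts model with $\beta<\infty$. It also applies to the hard-core model, where a vacant layer screens any boundary condition.

Let $\mu$ be as in Theorem 1, and let $m_{\rm even},m_{\rm odd}$ be the spatial averages of $\varphi$ over the two sublattices. By the mean ergodic theorem,
$$b=\tfrac14\,\mu\big(|m_{\rm even}-m_{\rm odd}|^2\big).$$
Suppose that $b>0$. Then a positive fraction of the ergodic components of $\mu$ under even translations have different one-site laws on the two sublattices. Each such component differs from its translate by $e_1$. So in both theorems it suffices to show that $b>0$.

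**Proof of Theorem 3.** Let $\varphi(1),\dots,\varphi(q)$ be unit vectors with pairwise inner products $-1/(q-1)$. We claim that
$$\mu(\sigma_0=\sigma_{e_1})\le r(\beta):=\frac{e^{-\beta}}{q-1+e^{-\beta}}.\tag{9}$$

This is clear for $\beta=\infty$. For $\beta<\infty$ we use an argument of Ferreira and Sokal [FeS]. On a finite bipartite graph, condition on the set of vertices coloured 1 or 2. Exchanging these two colours on one side gives a ferromagnetic Ising model. By Griffiths' inequality and colour symmetry, two vertices on opposite sides agree with probability at most $1/q$.

Apply this to $B_L$ with one edge deleted, and then restore that edge. The edge is monochromatic with probability at most $r(\beta)$. Since $r$ is continuous, both one-sided $\beta$-derivatives of the pressure are at least $-d\,r(\beta)$. Tangency gives (9).

Now $G(0)=1$, and (9) gives
$$-G(e_1)\ge\frac{1-qr(\beta)}{q-1}=\frac{1-e^{-\beta}}{q-1+e^{-\beta}}>p_d.$$
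By (3), $b>0$. For $\beta=\infty$, inequality (4) says that $\mu$ has maximal entropy. Hence so does almost every ergodic component. ∎

**Proof of Theorem 4.** Take $\Sigma=\{0,1\}$, $\lambda(1)=z/(1+z)$, $w(s,s')=1-ss'$ and $\varphi(s)=s$. Let $\rho$ be the density of $\mu$. Then $G(0)=\rho$, $G(e_1)=0$ and $a\ge\rho^2$. By (3), $b>0$ as soon as
$$\rho>\rho_0:=\frac{p_d}{1+p_d}=\frac1{2d}+O(d^{-2}).$$

We bound the density of any translation-invariant Gibbs measure by the occupancy argument of [DJPR]. Call a site *free* if it has no occupied neighbour. Let $u$ be the probability that a given site is free, so that $\rho=uz/(1+z)$. Let $Y$ be the number of free neighbours of the origin. Condition on all spins except those at the neighbours of the origin. By Jensen's inequality,
$$u=\mathbf E(1+z)^{-Y}\ge(1+z)^{-2du}\ge e^{-2duz}.$$
Equivalently,
$$z\le(1+z)\,\rho\,e^{2d(1+z)\rho}.$$
If $z\le2/d$ and $\rho\le\rho_0$, the right side is at most $e/(2d)+C_0/d^2$, for an absolute constant $C_0$.

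So for large $d$, every translation-invariant Gibbs measure at $z_0=e/(2d)+2C_0/d^2$ has $\rho>\rho_0$. The pressure is convex in $\log z$, so by tangency the same holds at every $z\ge z_0$. ∎

## 5. Height functions

### Proof of Theorem 2(b)

**Wrapping around a circle.** For an integer $\ell>4R$, let $\Sigma=\mathbb K/\ell\mathbb Z$, with the uniform measure and the weight induced by $w_0$. Since $\ell>4R$, the increments of an allowed configuration sum to zero around every plaquette. So the configuration lifts to a function $f:\mathbb Z^d\to\mathbb K$, unique up to an additive constant.

Apply Theorem 1 with $\varphi(s)=\frac\ell{2\pi}e^{2\pi is/\ell}\in\mathbb C=\mathbb R^2$. Then $G(0)-G(e_1)\le R^2/2$, and (2) gives
$$G(0)-a\le W_d\big(G(0)-G(e_1)\big)\le V,\qquad V:=W_dR^2/2 .$$
The left side is the spectral mass away from $k=0$. Hence, for all $x,y$ and every cube $B$,
$$\mathbf E|\varphi_x-\varphi_y|^2\le4V,\qquad\frac1{2|B|^2}\sum_{x,y\in B}\mathbf E|\varphi_x-\varphi_y|^2\le V.\tag{10}$$

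**The limit $\ell\to\infty$.** Along a subsequence, the laws of $\nabla f$ converge on all bounded measurable local functions. For $\mathbb K=\mathbb Z$ this is immediate.

For $\mathbb K=\mathbb R$ we have $\mathsf P\ge-\log\ell-C$, with $C$ independent of $\ell$. By (4), the differential entropy of $\sigma_{B'}$ is at least $-C|B'|$ for every cube $B'$. Tile a large cube $B'$ by copies of $B$. Describe $\sigma_{B'}$ by one spin, the increments on a spanning tree of each tile, and one connecting increment for each further tile. Subadditivity of entropy, with $B'\uparrow\mathbb Z^d$, shows that the tree increments in $B$ have differential entropy at least $-C|B|-\log(2R)$. They take values in a fixed bounded set, so their densities are uniformly integrable, as required.

The limit is a translation-invariant gradient Gibbs measure, because the Gibbs equations for cubes pass to the limit. For fixed $x,y$, the difference $|\varphi_x-\varphi_y|-|f_x-f_y|$ tends to zero uniformly. So in the limit (10) holds with $f$ in place of $\varphi$.

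**Fixing the additive constant.** For a cube $B$ of side $n$, put
$$h^B_x=f_x-|B|^{-2}\sum_{y,y'\in B}f_{x+y-y'}.$$
This is a stationary function of $\nabla f$. By the second bound in (10) and Jensen's inequality, $\mathbf E(h_0^B)^2\le V$. By telescoping, each component of $\nabla h^B-\nabla f$ is $1/n$ times an average of height differences. By the first bound in (10), it tends to zero in $L^2$.

A weak $L^2$ limit therefore gives a stationary field $h$ with $\nabla h=\nabla f$ and $\mathbf Eh_0^2\le V$. Subtract from $h$ its spatial average, which does not increase $\mathbf Eh_0^2$. By the ergodic theorem, almost surely
$$h_x=\lim_{L\to\infty}\Big(f_x-|B_L|^{-1}\sum_{y\in B_L}f_y\Big).$$
If $\mathbb K=\mathbb Z$, add to $h$ the constant in $(-\frac12,\frac12]$ that makes it integer-valued. This constant is translation invariant, hence orthogonal to $h_0$. So it adds at most $1/4$ to the second moment.

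Outside any finite set, the resulting heights and their differences determine each other. The Gibbs property of the gradient therefore gives the Gibbs property of the heights. ∎

### Proof of Theorem 2(a)

Take $w_0=\mathbf 1_{\{\pm1\}}$ and $R=1$ above. We obtain a stationary random homomorphism $h$ with
$$\mathbf Eh_0^2\le V':=W_d/2+1/4.$$

Let $N_L$ be the number of homomorphisms $B_L\to\mathbb Z$ modulo constants, and let $s_*=\lim|B_L|^{-1}\log N_L$. The circle model has $\ell N_L$ configurations on $B_L$. So by (4) its gradient has entropy at least $s_*$ per site. By upper semicontinuity of entropy, the same holds for $\nabla h$.

For $m>0$, let $\mathbf P_{L,m}$ be the measure on all homomorphisms $f:B_L\to\mathbb Z$ with weight $\exp(-m\sum_xf_x^2)$. Let $Z_L(m)$ be its partition function. The Gibbs variational inequality, applied to the law of $h|_{B_L}$, gives
$$\log Z_L(m)\ge(s_*-mV'-o(1))\,|B_L|.$$
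For $0<m'<m$ we also have $Z_L(m')\le N_L\sum_{j\in\mathbb Z}e^{-m'j^2}$. By convexity of $\log Z_L$,
$$\sum_{x}\mathbf E_{L,m}f_x^2\le\frac{\log Z_L(m')-\log Z_L(m)}{m-m'}.$$
Letting $L\to\infty$ and then $m'\downarrow0$, we obtain
$$\limsup_{L\to\infty}\frac1{|B_L|}\sum_{x\in B_L}\mathbf E_{L,m}f_x^2\le V'.\tag{11}$$

Now condition on the parity of $f_0$. Then $|f|$ satisfies the FKG inequality, as observed in [BHM]. We recall the proof. The possible values $g$ of $|f|$ form a distributive lattice. Their weights are $2^{k(g)}e^{-m\sum g_x^2}$, where $k(g)$ is the number of components of $\{g>0\}$. This set always contains one whole sublattice. Adding a site of the other sublattice changes $k$ by one minus the number of components adjacent to that site. This change increases as the set grows. So $k$ is supermodular, and the FKG lattice condition holds.

Let $\mathbf E_{\Lambda,m}$ refer to homomorphisms on $\Lambda\cup\partial\Lambda$ that vanish on $\partial\Lambda$, with weight $\exp(-m\sum f_y^2)$. Suppose that $(\Lambda\cup\partial\Lambda)+z\subset B_L$, and that the given parity makes $f$ even on $\partial\Lambda+z$. The event $\{f=0\text{ on }\partial\Lambda+z\}$ is decreasing in $|f|$. By FKG and the Markov property,
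$$\mathbf E_{\Lambda,m}f_x^2\le\mathbf E_{L,m}\big[f_{x+z}^2\,\big|\,\text{parity}\big].$$
For either parity, $(\frac12-o(1))|B_L|$ values of $z$ qualify. Summing over them and using (11) gives
$$\mathbf E_{\Lambda,m}f_x^2\le2V'=W_d+\tfrac12 .$$
Letting $m\downarrow0$ completes the proof. ∎
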